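\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title{On singular limits of the K\"ahler--Ricci flow\\ on Fano manifolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the normalized K\"ahler--Ricci flow on a Fano manifold of Picard number one can have a singular limit. In dimension $65$, and in every sufficiently large dimension, we construct a whole deformation class of such manifolds on which this happens for every initial metric. No member of the class carries a K\"ahler--Ricci soliton or an extremal K\"ahler metric. The proof combines a weight computation for linear sections of odd symplectic Grassmannians with a Hodge theoretic obstruction to $\C^\times$-actions.
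\end{abstract}

\section{Introduction}

\noindent On a Fano manifold $X$ the normalized K\"ahler--Ricci flow
\begin{equation}\label{eq::flow}
\partial_t\omega=-{\rm Ric}(\omega)+\omega,\qquad \omega(0)\in 2\pi c_1(X),
\end{equation}
exists for all time. The Hamilton--Tian conjecture, proved by Bamler \cite{Bam} and Chen--Wang \cite{CW}, says that it converges to a K\"ahler--Ricci soliton on a space $X_\infty$ which may be singular. This space is a $\mathbb Q$-Fano variety, and a degeneration of $X$ \cite{CW,CSW}. It remains to understand for which $X$ singularities really occur.

\noindent The first singular limits were found by Li--Tian--Zhu \cite{LTZ} on group compactifications. Delcroix \cite{Del2} gave further examples, and Miao--Wang \cite{MW} found some in dimension three. These manifolds have Picard number at least two. In Picard number one, the standard examples without K\"ahler--Einstein metrics have smooth limits. Tian's deformations of the Mukai--Umemura threefold \cite{T97} flow to a smooth K\"ahler--Einstein manifold \cite{SW}. Pasquier's horospherical manifolds \cite{Pas} are solitons by \cite{Del1}, and so are Fujita's K-unstable del Pezzo manifolds \cite{Fuj1}, see \cite{LW}. To our knowledge the following question has remained open: \emph{is the limit of the flow always smooth when $X$ has Picard number one?}

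\noindent The answer is negative, and it stays negative if one is allowed to deform the complex structure before starting the flow. Below $\delta$ is the stability threshold, so that $\delta<1$ means K-unstable. Deformations need not be small (Definition \ref{defn::class}).

\begin{thm}\label{thm::main}
For $n=65$, and for every sufficiently large $n$, there is an $n$-dimensional Fano manifold $X$ of Picard number one such that every $X'$ in its deformation class satisfies the following.
\begin{enumerate}
\item $\delta(X')<1$, and $X'$ has no non-trivial $\C^\times$-action.
\item $X'$ carries no K\"ahler--Ricci soliton, and no extremal K\"ahler metric in any K\"ahler class.
\end{enumerate}
Moreover one can arrange that $\delta(X')\le Cn^{-1/8}$, with $C$ an absolute constant.
\end{thm}

\begin{cor}\label{cor::flow}
For every such $X'$ and every initial metric, the solution of \eqref{eq::flow} satisfies
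$$\lim_{t\to\infty}\ \max_{X'}|{\rm Rm}(\omega(t))|=\infty,$$
and its limit is a singular variety.
\end{cor}

\noindent K-instability and the absence of vector fields on $X$ itself would not be enough for this conclusion. The complex structure may jump in the limit and acquire new symmetries, as it does in Tian's example. We therefore need an obstruction to symmetries which survives arbitrary smooth deformations. Our second result provides one.

\begin{thm}\label{thm::hodge}
Let $X$ be a Fano manifold of dimension $n\ge3$ and Picard number one. If $h^{1,n-1}(X)\neq0$, then $X$ has no non-trivial $\C^\times$-action.
\end{thm}

\noindent For $n=3$ this is contained in the classification of Fano threefolds of Picard number one with infinite automorphism group \cite{KPS}. Our proof uses no classification.

\noindent The manifolds of Theorem \ref{thm::main} are double covers of linear sections of odd symplectic Grassmannians. A branch divisor of large degree makes $h^{1,n-1}$ non-zero. It also improves stability, so the ambient space has to be very unstable. Hwang--Kim--Park \cite{HKP} showed that odd symplectic Grassmannians can have arbitrarily small greatest Ricci lower bound. To pass to linear sections we use the Koszul computation of weights of Arezzo--Della Vedova \cite{AD}. We reprove the special cases of both computations that we need. We do not identify the singular limit, and we do not claim that $65$ is the least possible dimension.

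\noindent Section \ref{sec::pre} collects the known results we use. Theorem \ref{thm::hodge} is proved in Section \ref{sec::hodge}. The double covers are studied in Section \ref{sec::cover}, using three lemmata proved in Section \ref{sec::lem}. Theorem \ref{thm::main} and Corollary \ref{cor::flow} are deduced in Section \ref{sec::app}.

\section{Preliminaries}\label{sec::pre}

We work over $\C$. We count K\"ahler--Einstein metrics among solitons, and metrics of constant scalar curvature among extremal metrics.

\begin{defn}\label{defn::class}
Two compact K\"ahler manifolds are in the same \emph{deformation class} if they are joined by a finite chain of proper holomorphic submersions with connected bases and K\"ahler fibres.
\end{defn}

\begin{rem}\label{rem::class}
Hodge numbers are constant on a deformation class. If $b_2=1$, then $c_1$ is a real multiple of a K\"ahler class, and the sign of this multiple is locally constant in families. Hence the deformation class of a Fano manifold of Picard number one consists of Fano manifolds of Picard number one.
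\end{rem}

\begin{defn}
Let $X$ be a Fano manifold, $L$ an ample line bundle, and $E$ a prime divisor over $X$ with log discrepancy $A(E)$. Set
$$S(L;E)=\lim_{m\to\infty}\frac{\sum_{j\ge1}\dim\{s\in H^0(X,L^m)\mid {\rm ord}_E(s)\ge j\}}{m\,h^0(X,L^m)}.$$
The \emph{stability threshold} \cite{FO,BJ} is $\delta(X)=\inf_E A(E)/S(K_X^{-1};E)$.
\end{defn}

We need two facts about $\delta$. A K\"ahler--Einstein Fano manifold is K-semistable \cite{T97}, and so has $\delta\ge1$ \cite{FO,BJ}. In an algebraic family of Fano manifolds over a smooth base, $\delta$ is lower semicontinuous for the Zariski topology \cite{BL}.

\medskip

Now let $\C^\times$ act on a projective manifold $X$. The normal bundle of a component $Z$ of the fixed locus splits as $N^+\oplus N^-$ according to the sign of the weights. Let $n_\pm(Z)$ be the ranks, and put
$$Z^+=\{x\mid \lim_{t\to0}t\cdot x\in Z\},\qquad Z^-=\{x\mid \lim_{t\to\infty}t\cdot x\in Z\}.$$
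By Bia\l ynicki-Birula \cite{BB}, $Z^\pm$ is smooth and locally closed. It is a bundle of affine spaces over $Z$, and its tangent bundle along $Z$ is $T_Z\oplus N^\pm$. The sets $Z^+$ partition $X$, and so do the sets $Z^-$. Exactly one component, the \emph{source}, has $n_-=0$, and exactly one, the \emph{sink}, has $n_+=0$. Finally, by \cite{CS,Fjk},
\begin{equation}\label{eq::BB}
h^{p,q}(X)=\sum_Z h^{p-n_-(Z),\,q-n_-(Z)}(Z),
\end{equation}
and the same formula holds with $n_+$ in place of $n_-$.

\begin{defn}\label{defn::Y}
Fix integers $k\ge2$ and $a\ge1$. Let $W$ be a symplectic vector space of dimension $2(k+a-1)$, and extend its form to $V=W\oplus\C e$ with kernel $\C e$. The \emph{odd symplectic Grassmannian} $Y=Y_{k,a}$ is the variety of isotropic $k$-planes $U\subset V$. We denote by $\OO(1)$ the Pl\"ucker line bundle and put
$$\Sigma=\{U\in Y\mid e\in U\},\qquad \Sigma_\infty=\{U\in Y\mid U\subset W\}.$$
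\end{defn}

The variety $Y$ is the smooth zero scheme of a section of $\bigwedge^2\mathcal U^*$ on the Grassmannian of $V$, where $\mathcal U$ is the tautological bundle. It is a Fano manifold of Picard number one \cite{Mih,Pas}, with $K_Y^{-1}=\OO(r)$ and of dimension $N$, where
\begin{equation}\label{eq::rN}
r=k+2a,\qquad N=\frac{k(k+4a-1)}2=\binom r2-\binom{2a}2.
\end{equation}
The subvarieties $\Sigma$ and $\Sigma_\infty$ are the Grassmannians of isotropic $(k-1)$-planes and $k$-planes of $W$. They are homogeneous under $Sp(W)$, and have codimension $2a$ and $k$ in $Y$. Note that $\dim\Sigma=(k-1)(k+4a)/2>k$. Pasquier--Perrin \cite{PP} proved that $Y$ is locally rigid, in the sense that
\begin{equation}\label{eq::rigid}
H^1(Y,T_Y)=0.
\end{equation}

\section{The case $h^{1,n-1}\ne0$}\label{sec::hodge}

\begin{proof}[Proof of Theorem \ref{thm::hodge}]
Suppose that $\C^\times$ acts non-trivially on $X$. Let $L$ be the ample generator of ${\rm Pic}(X)\simeq\mathbb Z$, and write $K_X^{-1}=L^\iota$.

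By Mori--Sumihiro \cite{MS}, a projective manifold with a non-zero vector field vanishing on an irreducible ample divisor is a projective space. Since $h^{1,n-1}(\PP^n)=0$, all fixed components of $X$ have dimension at most $n-2$. In particular the source does not contribute to $h^{1,n-1}(X)$ in \eqref{eq::BB}. So there is a fixed component $Z$ with
$$n_-(Z)=1,\qquad h^{0,n-2}(Z)\neq0.$$
It follows that $\dim Z=n-2$ and $n_+(Z)=1$. Let $\alpha>0$ and $-\beta<0$ be the weights of the line bundles $N^+$ and $N^-$.

Since $h^{1,1}(X)=1$, formula \eqref{eq::BB} shows that $Z$ is the only component with $n_-=1$. It also shows that the source has $h^{1,1}=0$, so it is a point $p$. Thus $p^+\simeq\C^n$ is open in $X$, and the only divisor in its complement is $D=\overline{Z^+}$. Hence $D$ generates ${\rm Pic}(X)$, that is $D\in|L|$. In the same way the sink is a point $q$, and $D'=\overline{Z^-}\in|L|$. The cells $Z^\pm$ are open in their closures, so $N^-\simeq\OO(D)|_Z$ and $N^+\simeq\OO(D')|_Z$. By adjunction,
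\begin{equation}\label{eq::KZ}
K_Z^{-1}=L^{\iota-2}|_Z.
\end{equation}

We claim that $\iota\ge n$. Let $w_p$ and $w_q$ be the sums of the absolute values of the weights on $T_pX$ and $T_qX$. The natural linearization of $\OO(D)$ has weight $0$ at $p$ and $-\beta$ on $Z$. That of $K_X^{-1}$ has weight $w_p$ at $p$ and $\alpha-\beta$ on $Z$. Two linearizations of $L^\iota$ differ by a character, so $w_p-(\alpha-\beta)=\iota\beta$. Reversing the action gives $w_q-(\beta-\alpha)=\iota\alpha$. Therefore
$$w_p+w_q=\iota(\alpha+\beta).$$

The group $\mu_\beta$ of $\beta$-th roots of unity acts trivially on $T_Z\oplus N^-$. Hence it acts trivially on the irreducible variety $Z^-$, and so on $D'$. Since $D'\neq D$, the invariant divisor $D'$ meets $p^+$, and therefore contains $p$. So at least $n-1$ of the $n$ positive weights on $T_pX$ are multiples of $\beta$, and $w_p>(n-1)\beta$. Likewise $w_q>(n-1)\alpha$. This proves the claim.

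Thus $\iota\ge3$, and by \eqref{eq::KZ} the manifold $Z$ is Fano of dimension $n-2\ge1$. This contradicts $h^{0,n-2}(Z)\ne0$.
\end{proof}

\section{The case of double covers}\label{sec::cover}

We now construct K-unstable manifolds to which Theorem \ref{thm::hodge} applies. Let $Y=Y_{k,a}$, and fix integers $c,d$ such that
\begin{equation}\label{eq::data}
0\le c\le k,\qquad 3\le d<\iota\le2d,\qquad\text{where}\quad\iota=r-c-d.
\end{equation}

\begin{defn}\label{defn::X}
Let $\ell_1,\dots,\ell_c\in H^0(Y,\OO(1))$ cut both $Y$ and $\Sigma$ transversally, in $Y'$ and $\Sigma'$ respectively. Let $f\in H^0(Y,\OO(2d))$ cut both $Y'$ and $\Sigma'$ transversally. The double cover
$$\pi\colon X=\{y^2=f\}\to Y'$$
is called a \emph{manifold of type} $(k,a,c,d)$. Its dimension is $n=N-c\ge3$.
\end{defn}

The transversality conditions are open, and by Bertini's theorem they hold for general $\ell_i$ and $f$. We also write $\OO(1)$ for the pull-back of $\OO(1)$ to $X$. Put
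$$S_{k,a}=\frac{\int_0^1t^{2a}(1-t^2)^{k-1}dt}{\int_0^1t^{2a-1}(1-t^2)^{k-1}dt}
=\frac{\Gamma(a+\frac12)\,\Gamma(a+k)}{\Gamma(a)\,\Gamma(a+k+\frac12)}.$$

\begin{thm}\label{thm::cover}
A manifold $X$ of type $(k,a,c,d)$ is Fano of Picard number one. Every $X'$ in its deformation class has no non-trivial $\C^\times$-action, and satisfies
\begin{equation}\label{eq::delta}
\delta(X')\le\frac{2a}{\iota\,S_{k,a}}\le\frac{\sqrt{(4a+2)(k+a)}}{\iota}.
\end{equation}
\end{thm}

\begin{proof}
By adjunction and the Hurwitz formula $K_X^{-1}=\OO(\iota)$, so $X$ is Fano. By the Lefschetz theorem $b_2(Y')=1$. The anti-invariant part of $H^2(X,\mathbb Q)$ is the group $H^2_c$ of a rank one local system on $Y'\setminus\{f=0\}$. It vanishes because this variety is smooth and affine of dimension at least three. So $X$ has Picard number one.

By Lemma \ref{lem::cohom} we have $h^{1,n-1}(X)\ne0$. Remark \ref{rem::class} and Theorem \ref{thm::hodge} then show that no $X'$ has a non-trivial $\C^\times$-action.

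Let $\delta_0=2a/(\iota S_{k,a})$. The subvariety $\pi^{-1}(\Sigma')\subset X$ is smooth of codimension $2a$. It is connected, since $\dim\Sigma'>0$ and the branch divisor is ample. The exceptional divisor $E$ of its blow-up has $A(E)=2a$. By Lemma \ref{lem::section},
$$S(K_X^{-1};E)=\iota\,S(\OO(1);E)\ge\iota\,S_{k,a}.$$
Hence $\delta\le\delta_0$ for every manifold of type $(k,a,c,d)$.

We extend this bound to the deformation class. By boundedness \cite{KMM}, there is an $m$ such that $K^{-m}$ is very ample on all $n$-dimensional Fano manifolds. Let $\mathcal H$ be the open subset of the Hilbert scheme parametrizing those which have the Hilbert polynomial of $X$ and are embedded by the complete system $|K^{-m}|$. For such a manifold $M\subset\PP$, Kodaira--Nakano vanishing and the Euler sequence give $H^2(T_M)=0$ and $H^1(T_\PP|_M)=0$. So $H^1(N_{M/\PP})=0$, and $\mathcal H$ is smooth.

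A holomorphic family of Fano manifolds with this Hilbert polynomial is locally induced by a map to $\mathcal H$, and ${\rm Aut}(\PP)$ is connected. Therefore the whole deformation class of $X$ is represented in one connected component $\mathcal H_0$, which is irreducible. By Lemma \ref{lem::cohom}, manifolds of type $(k,a,c,d)$ fill a non-empty subset of $\mathcal H_0$ which is open in the analytic topology. The set $\{\delta>\delta_0\}\subset\mathcal H_0$ is Zariski open and disjoint from this subset. Hence it is empty.

Finally, log-convexity of $\Gamma$ gives
$$\frac{x}{\sqrt{x+1/2}}\le\frac{\Gamma(x+\frac12)}{\Gamma(x)}\le\sqrt x\qquad(x>0).$$
So $S_{k,a}\ge a/\sqrt{(a+\frac12)(k+a)}$, which is the second inequality in \eqref{eq::delta}.
\end{proof}

\begin{cor}\label{cor::nometric}
In the situation of Theorem \ref{thm::cover}, suppose that $\iota S_{k,a}>2a$. Then no $X'$ in the deformation class of $X$ carries a K\"ahler--Ricci soliton or an extremal K\"ahler metric.
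\end{cor}

\begin{proof}
A soliton which is not Einstein has a non-zero holomorphic Killing field. So does an extremal metric of non-constant scalar curvature. The closure of the flow of such a field is a non-trivial compact torus in the linear algebraic group ${\rm Aut}(X')$. Its complexification contains a copy of $\C^\times$, which Theorem \ref{thm::cover} excludes.

Since $b_2(X')=1$, a K\"ahler metric of constant scalar curvature on $X'$ is Einstein. So in the remaining cases $X'$ is K\"ahler--Einstein, which contradicts $\delta(X')<1$.
\end{proof}

\section{Proofs of the lemmata}\label{sec::lem}

Let $R=\bigoplus_mR_m$, where $R_m=H^0(Y,\OO(m))$. This ring is Cohen--Macaulay, by Kodaira vanishing. The first lemma is the usual description of $R$ in terms of the horospherical structure of $Y$ (compare \cite{Pas,HKP}).

\begin{lem}\label{lem::ambient}
There is a bigrading $R_m=\bigoplus_{i+j=m}R_{i,j}$ with the following properties.
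\begin{enumerate}
\item $R_{1,0}$ and $R_{0,1}$ are spanned by the Pl\"ucker coordinates on the first and on the second summand of $\bigwedge^kV=(\bigwedge^{k-1}W\wedge e)\oplus\bigwedge^kW$.
\item The elements of $R_{i,j}$ vanish to order at least $j$ along $\Sigma$.
\item The functions $h(m)=\dim R_m$ and $w(m)=\sum_jj\dim R_{m-j,j}$ are polynomials for $m\ge0$, and $w(m)/(m\,h(m))\to S_{k,a}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be the variety of isotropic flags $A\subset B\subset W$ with $\dim A=k-1$ and $\dim B=k$. The $k$-planes $U$ with $A\subset U\subset B\oplus\C e$ form a $\PP^1$-bundle over $F$. It maps birationally onto $Y$, because a general $U$ determines $A=U\cap W$ and $B=(U+\C e)\cap W$. On this bundle $\det U$ is the tautological line in $(\det A\wedge e)\oplus\det B$. Hence
$$R_m=\bigoplus_{i+j=m}R_{i,j},\qquad R_{i,j}=H^0\big(F,(\det A^*)^i\otimes(\det B^*)^j\big),\quad i,j\ge0.$$
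By the Borel--Weil theorem, $R_{m-j,j}$ is the irreducible $Sp(W)$-module of highest weight
$$(\underbrace{m,\dots,m}_{k-1},\,j,\,\underbrace{0,\dots,0}_{a-1}).$$
Irreducibility gives (1). It also shows that $R_{i,j}$ is spanned by products of $i$ elements of $R_{1,0}$ and $j$ elements of $R_{0,1}$. The latter vanish on $\Sigma$, which gives (2).

By Weyl's formula, $\dim R_{m-j,j}$ is a polynomial in $(m,j)$. Up to a constant, its top degree part is the product of the pairings of the highest weight with the positive roots, omitting those which vanish identically. The factors which involve $j$ come from the following roots:
\begin{itemize}
\item $\varepsilon_s\pm\varepsilon_k$ with $s<k$, which give $(m^2-j^2)^{k-1}$;
\item $\varepsilon_k\pm\varepsilon_s$ with $s>k$, and $2\varepsilon_k$, which give a multiple of $j^{2a-1}$.
\end{itemize}
So $h$ and $w$ are polynomials, and the distribution of $t=j/m$ converges to the probability measure on $[0,1]$ proportional to $t^{2a-1}(1-t^2)^{k-1}dt$. Its mean is $S_{k,a}$.
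\end{proof}

\begin{lem}\label{lem::section}
Let $X$ be of type $(k,a,c,d)$, and let $E$ be the exceptional divisor of the blow-up of $\pi^{-1}(\Sigma')$. Then
$$S(\OO(1);E)\ge\frac{N+1}{n+1}\,S_{k,a}.$$
\end{lem}

\begin{proof}
Write $\ell_s=\ell_s^0+\ell_s^1$ with $\ell_s^0\in R_{1,0}$ and $\ell_s^1\in R_{0,1}$. We first show that $\ell_1^0,\dots,\ell_c^0$ is a regular sequence. The map
$$Y\setminus\Sigma_\infty\to\Sigma,\qquad U\mapsto(U\cap W)\oplus\C e$$
is $Sp(W)$-equivariant, so its fibres all have the same dimension. Outside $\Sigma_\infty$, the common zero locus of the $\ell_s^0$ is the preimage of $\Sigma'$, which has codimension $c$. Moreover $\Sigma_\infty$ has codimension $k\ge c$. Since $R$ is Cohen--Macaulay, the sequence is regular.

The section ring of $Y'$ is $R'=R/(\ell_1,\dots,\ell_c)$. Let $\mathcal F^jR'$ be the image of $\bigoplus_{i\ge0,\,j'\ge j}R_{i,j'}$. The associated graded ring is a quotient of $R/(\ell_1^0,\dots,\ell_c^0)$. The two rings have the same Hilbert function, so they are equal.

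We compute its total weight with the Koszul complex, as in \cite[Lemma 5.3 and Theorem 4.1]{AD}. Each $\ell_s^0$ has degree $1$ and weight $j=0$. So the dimension and the total weight in degree $m\ge c$ are
$$h'(m)=\sum_{s=0}^c(-1)^s\binom cs h(m-s),\qquad w'(m)=\sum_{s=0}^c(-1)^s\binom cs w(m-s).$$
If $h$ has leading term $vm^N/N!$, then by Lemma \ref{lem::ambient} the leading term of $w$ is $vS_{k,a}m^{N+1}/N!$. The leading terms of $h'$ and $w'$ are therefore
$$\frac{v\,m^n}{n!}\qquad\text{and}\qquad\frac{(N+1)\,vS_{k,a}\,m^{n+1}}{(n+1)!}.$$

Now $H^0(X,\OO(m))=R'_m\oplus yR'_{m-d}$. By Lemma \ref{lem::ambient}(2), the elements of $\mathcal F^jR'_m\oplus y\mathcal F^jR'_{m-d}$ have ${\rm ord}_E\ge j$. Hence
$$S(\OO(1);E)\ge\lim_{m\to\infty}\frac{w'(m)+w'(m-d)}{m\,\big(h'(m)+h'(m-d)\big)}=\frac{N+1}{n+1}\,S_{k,a},$$
as claimed.
\end{proof}

\begin{lem}\label{lem::cohom}
Let $X$ be of type $(k,a,c,d)$. Then $h^{1,n-1}(X)\neq0$, and every sufficiently small deformation of $X$ is again of type $(k,a,c,d)$.
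\end{lem}

\begin{proof}
Let $Q$ be the total space of $\OO_Y(d)$, and let $Y\subset\PP$ be the Pl\"ucker embedding. In $Q$ the manifold $X$ is defined by $\ell_1=\dots=\ell_c=y^2-f=0$. We have exact sequences
\begin{gather}
0\to T_X\to T_Q|_X\to N_{X/Q}=\OO_X(1)^{\oplus c}\oplus\OO_X(2d)\to0,\label{eq::normal}\\
0\to\OO_X(d)\to T_Q|_X\to\pi^*T_Y\to0.\label{eq::vertical}
\end{gather}

\emph{The Hodge number.} Since $\iota\ge2$, the Euler sequence and Kodaira vanishing give $H^0(X,\pi^*T_\PP(-\iota))=0$. So $H^0(X,\pi^*T_Y(-\iota))=0$ as well. As $d<\iota$, sequence \eqref{eq::vertical} gives $H^0(T_Q|_X(-\iota))=0$. Twisting \eqref{eq::normal} by $K_X=\OO(-\iota)$, we obtain an injection
$$H^0(X,\OO(2d-\iota))\hookrightarrow H^1(X,T_X\otimes K_X)=H^1(X,\Omega_X^{n-1}).$$
The left hand side is non-zero because $\iota\le2d$. So $h^{1,n-1}(X)=h^{n-1,1}(X)\ne0$.

\emph{Deformations.} The variety $Y$ is a scheme-theoretic linear section of the Grassmannian, so it is cut out in $\PP$ by quadrics. Thus $N_{Y/\PP}$ is a subbundle of a sum of copies of $\OO(2)$, and $H^0(N_{Y/\PP}(-d))=0$ because $d\ge3$. The Euler sequence and Kodaira vanishing give $H^1(T_\PP(-d)|_Y)=0$. Together with \eqref{eq::rigid}, this shows that
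$$H^1(Y,T_Y(-b))=0\qquad\text{for }b\in\{0,d\}.$$
For these values of $b$ and for $1\le s\le c$ we have $r-b-s\ge\iota>0$. Nakano vanishing then gives
$$H^{1+s}(Y,T_Y(-b-s))=H^{1+s}\big(Y,\Omega_Y^{N-1}(r-b-s)\big)=0.$$
From the Koszul resolution of $\OO_{Y'}$ we deduce that
$$H^1(X,\pi^*T_Y)=H^1(Y',T_Y|_{Y'})\oplus H^1(Y',T_Y(-d)|_{Y'})=0.$$
Since $H^1(X,\OO(d))=0$, sequence \eqref{eq::vertical} gives $H^1(T_Q|_X)=0$. So the map $H^0(N_{X/Q})\to H^1(T_X)$ is surjective.

Now $H^0(X,\OO(1))=R'_1$ and $H^0(X,\OO(2d))=R'_{2d}\oplus yR'_d$, and $R\to R'$ is surjective. Hence every section of $N_{X/Q}$ is obtained by varying the equations
$$\ell_1=\dots=\ell_c=0,\qquad y^2+gy=f,\qquad(\ell_s\in R_1,\ g\in R_d,\ f\in R_{2d}).$$
This family has surjective Kodaira--Spencer map at $X$, so it is complete there, by the Kodaira--Spencer completeness theorem. After completing the square, its members near $X$ are of type $(k,a,c,d)$.
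\end{proof}

\section{Applications and examples}\label{sec::app}

By Theorem \ref{thm::cover} and Corollary \ref{cor::nometric}, it only remains to choose the integers $k,a,c,d$. The next two propositions do this, and together they prove Theorem \ref{thm::main}.

\subsection{An example of dimension $65$}

Let $Y=Y_{10,1}$ be the variety of isotropic $10$-planes for a skew form of rank $20$ on $\C^{21}$. By \eqref{eq::rN}, $r=12$ and $N=65$.

\begin{prop}
The double cover of $Y_{10,1}$ branched along a general divisor in $|\OO(8)|$ has the properties (1) and (2) of Theorem \ref{thm::main}.
\end{prop}

\begin{proof}
Here $c=0$, $d=4$ and $\iota=8$, so \eqref{eq::data} holds. Moreover
$$S_{10,1}=\frac{4^{10}}{21\binom{20}{10}}=\frac{1048576}{3879876}>\frac14,$$
so that $\iota S_{10,1}>2=2a$.
\end{proof}

\subsection{All large dimensions}

\begin{prop}
For every sufficiently large $n$ there are $k,a,c,d$ satisfying \eqref{eq::data}, with $N-c=n$, for which the right hand side of \eqref{eq::delta} is $O(n^{-1/8})$.
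\end{prop}

\begin{proof}
Define $r$ by $\binom{r-1}2\le n<\binom r2$, and put $u=\binom r2-n$, so that $1\le u\le r-1$. Let $a\ge1$ be the largest integer with $\binom{2a}2\le u$, and set
$$k=r-2a,\qquad c=u-\binom{2a}2,\qquad d=\Big\lceil\frac{r-c}3\Big\rceil.$$
By \eqref{eq::rN} we have $N-c=n$. From $a^2\le\binom{2a}2<r$ we get $a<\sqrt r$. Maximality of $a$ gives $c<\binom{2a+2}2-\binom{2a}2=4a+1$. Therefore
$$k=r+O(\sqrt r),\qquad c=O(\sqrt r),\qquad \iota=\Big\lfloor\frac{2(r-c)}3\Big\rfloor=\frac{2r}3+O(\sqrt r).$$
We always have $\iota\le2d$, and the other conditions in \eqref{eq::data} hold for large $r$. The right hand side of \eqref{eq::delta} is $O(r^{3/4}/r)=O(n^{-1/8})$. In particular it is less than $1$ for large $n$.
\end{proof}

\subsection{The limit of the flow}

\begin{proof}[Proof of Corollary \ref{cor::flow}]
Write $X'=(M,J)$. Suppose that the curvature is bounded along a sequence of times $t_i\to\infty$. We recall the standard argument which produces a smooth limit (see \cite{ST}).

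By the doubling time estimate, the curvature is uniformly bounded on the intervals $[t_i,t_i+\tau]$, for some $\tau>0$. Perelman's estimates bound the diameter and rule out collapsing, and Shi's estimates bound the derivatives of the curvature. By Hamilton's compactness theorem, after passing to a subsequence, there are diffeomorphisms $\phi_i$ of $M$ such that $(\phi_i^*J,\phi_i^*\omega(t_i+t))$ converges smoothly, for $0<t<\tau$, to a solution of \eqref{eq::flow} on a Fano manifold $(M,J_\infty)$. Perelman's entropy is monotone and bounded along the original flow. Hence it is constant on the limit, which is therefore a K\"ahler--Ricci soliton.

By Kuranishi's theorem, for large $i$ the manifold $(M,\phi_i^*J)\simeq X'$ is an arbitrarily small deformation of $(M,J_\infty)$. So $(M,J_\infty)$ belongs to the deformation class of $X$. This contradicts Theorem \ref{thm::main}, and proves the first assertion.

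By \cite{CW,CSW}, the flow converges smoothly to its limit $X'_\infty$ away from the singular locus of that variety. If $X'_\infty$ were smooth, the curvature would stay bounded along a sequence of times tending to infinity. We have just excluded this.
\end{proof}

\end{document}
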